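\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\haus}{\mathcal H_{|\cdot|}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\er}{er}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title[Least Hausdorff dimension in two step groups]
{The least Hausdorff dimension of compact sets in generic two step stratified groups}
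\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\textsc{Abstract.}
In a generic two step stratified group, smooth surfaces have degree at least $3$ and smooth submanifolds of codimension two have degree $Q-2$. We show that these numbers bound from below the Hausdorff dimension of arbitrary compact sets of the same topological dimension, up to an error $\ep$. This holds for random groups whose layers have dimensions $m$ and $\ell$ with $C_\ep m\le\ell\le\binom m2-C_\ep m$, a range which is optimal up to the constant. The two least dimensions add up to almost $Q+1$, so neither bound can be obtained by intersecting with translates of a complementary set. As an application, we find nilmanifolds whose finite covers have power law systolic freedom modulo two.
\end{quote}

\tableofcontents

\section{Introduction}

This paper is concerned with how small a set of given topological dimension can be in a stratified group $\G$. Let $q$ and $Q$ be the topological and the Hausdorff dimension of $\G$. The problem, which goes back to Gromov \cite{Gr}, is to compute
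$$
d_p(\G)=\inf\{\dim_H A:\ A\subset\G\text{ compact},\ \dim_{\rm top}A\ge p\},
$$
where $\dim_H$ refers to the Carnot-Carath\'eodory distance.

For submanifolds of class $C^{1,1}$ the answer follows from the work of Magnani and Vittone \cite{MV}. If the submanifold has degree $d$, then its $d$-dimensional spherical measure is positive, and its blow-up at a point of maximum degree is a homogeneous subgroup of degree $d$. So the least Hausdorff dimension of a smooth $p$-dimensional submanifold is the least degree $s_p(\G)$ of a $p$-dimensional homogeneous subgroup. We ask whether this algebraic number still controls the dimension when there is no tangent space to blow up.

Gromov's lower bounds for $d_p$ come from transversality, see \cite{Gr} and the exposition in \cite{Pa}. A set of topological codimension $k$ meets some $k$-dimensional polyhedron stably. If the polyhedron can be made horizontal, then moving it around shows that the set has Hausdorff dimension at least $Q-k$. This settles the case of codimension one and that of the Heisenberg groups. In codimension two, it applies to generic distributions of rank $m$ and corank $\ell$ when $2\ell\le m-2$. However, $\ell$ can be as large as $\binom m2$ in a two step group, and most of these groups contain no horizontal surface.

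We treat such groups under two conditions on the bracket, stated precisely in Definition~\ref{cond}. The \emph{effective rank} $\er(\G)$ is the least ratio between the trace norm and the operator norm of the forms $\lambda([\cdot,\cdot])$, where $\lambda$ is a nonzero functional on the second layer. The group is \emph{$k$-free} if any $k$ horizontal vectors generate a free two step subalgebra, with uniform bounds.

\begin{teo}\label{codim}
For every $\ep\in(0,1)$ there is $\Lambda$ with the following property. If $\G$ is a two step stratified group with $\er(\G)\ge\Lambda$, then every compact set $A\subset\G$ with $\dim_{\rm top}A\ge q-2$ satisfies
$$\dim_HA\ge Q-2-\ep.$$
\end{teo}

\begin{teo}\label{surf}
For every $\ep\in(0,1)$ there is $k$ with the following property. If $\G$ is a $k$-free two step stratified group, then every compact set $A\subset\G$ with $\dim_{\rm top}A\ge2$ satisfies
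$$\dim_HA\ge3-\ep.$$
\end{teo}

The numbers $\Lambda$ and $k$ do not depend on the dimension of $\G$. This is what makes the two hypotheses generic. A \emph{random group of type $(m,\ell)$} has first layer $\R^m$, and its second layer is a uniformly distributed $\ell$-dimensional subspace of $\Lambda_2\R^m$. The bracket $[x,y]$ is the orthogonal projection of $x\wedge y$ onto this subspace. Up to isomorphism, every two step stratified group arises from some subspace in this way.

\begin{teo}\label{generic}
For every $\ep\in(0,1)$ there is $C_\ep$ such that each of the following statements holds with probability at least $1-e^{-m}$ for a random group of type $(m,\ell)$.
\begin{itemize}
\item[(i)] If $1\le\ell\le\binom m2-C_\ep m$, then Theorem~\ref{codim} applies and
$$Q-2-\ep\le d_{q-2}(\G)\le s_{q-2}(\G)=Q-2.$$
\item[(ii)] If $\ell\ge C_\ep m$, then Theorem~\ref{surf} applies and
$$3-\ep\le d_2(\G)\le s_2(\G)=3.$$
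\end{itemize}
\end{teo}

Where both statements hold we have $d_2+d_{q-2}\ge Q+1-2\ep$, while transversality gives bounds which add up to $Q$. The excess has a Riemannian consequence. Let $\Gamma$ be a lattice of $\G$ such that $\delta_n\Gamma\subset\Gamma$ for all positive integers $n$, where $\delta_n$ are the dilations. Fix a left invariant Riemannian metric on $\G$. The nilmanifolds $M_n=\delta_n\Gamma\backslash\G$ are diffeomorphic to $M_1$ and cover it with degree $n^Q$. Denote by $\sys_p$ the infimum of the volumes of homologically nontrivial $p$-cycles with coefficients in $\Z_2$.

\begin{teo}\label{systole}
If $\G$ satisfies the hypotheses of Theorems~\ref{codim} and~\ref{surf} and $\Gamma$ is as above, then there is $c>0$ such that for every $n$
$$
\sys_2(M_n)\ge c\,n^{3-\ep},\qquad \sys_{q-2}(M_n)\ge c\,n^{Q-2-\ep}.
$$
Such pairs $(\G,\Gamma)$ exist for every $\ep\in(0,1)$. In particular, for $\ep=1/4$ we obtain
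$$
\sys_2(M_n)\,\sys_{q-2}(M_n)\ge c'\,\vol(M_n)^{1+\frac1{2Q}}.
$$
\end{teo}

Systolic freedom modulo two was discovered by Freedman \cite{Fr}. The first examples with a power law were built from quantum codes by Freedman and Hastings \cite{FH}, and others appear in the recent work of Fraczyk and Lowe on locally symmetric spaces \cite{FL}. No power law is possible in dimension and codimension one \cite{ABG}. Theorem~\ref{systole} shows that in the next pair of dimensions it occurs for the covers of a single nilmanifold.

Let us describe the proofs. For Theorem~\ref{codim} we measure how often a random triangle links the set $A$. If the Hausdorff codimension of $A$ exceeds two, then the linking class is stable under small motions of the triangle. Large effective rank turns this stability into invariance under long vertical translations. The triangle can then be subdivided as if the group were abelian. The key Lemma~\ref{poincare} is a relative of the vertical versus horizontal inequalities of Austin, Naor and Tessera \cite{ANT}. The idea of forcing a cocycle to be almost constant along the fibers of a twisted bundle comes from the codes of Hastings, Haah and O'Donnell \cite{HHO}.

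For Theorem~\ref{surf} we color $A$ so that three colors never meet. Triple junctions of a Voronoi partition of the first layer are vertical. We bend them into horizontal helices, which are harder to hit, and we remove the remaining defects by an induction on the exponent. The random partitions are those of Miller, Peng and Xu \cite{MPX}. The outcome, Proposition~\ref{width}, bounds the Urysohn $1$-width by the Hausdorff content of exponent $3-\ep$. With exponent $2$ such a bound holds in every metric space \cite{LLNR}.

Sections~\ref{seccodim} and~\ref{secsurf} contain these two proofs and are independent of each other. The last section deals with random groups and nilmanifolds, and lists what remains open.

\section{Preliminaries}

A two step stratified group is a vector space $\G=V_1\oplus V_2$ with product
$$(x,z)(x',z')=\big(x+x',\,z+z'+\tfrac12[x,x']\big),\qquad [x,x']=b(x\wedge x'),$$
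where $b:\Lambda_2V_1\to V_2\ne0$ is linear and onto. We put $m=\dim V_1$ and $\ell=\dim V_2$, so that $q=m+\ell$ and $Q=m+2\ell$. The dilations are $\delta_r(x,z)=(rx,r^2z)$. Translations are affine maps and preserve the Lebesgue measure. Segments and triangles are always understood in the affine sense.

We fix a scalar product on $V_1$, which induces one on $\Lambda_2V_1$. For any scalar product on $V_2$ such that $|[x,y]|\le|x||y|$, the formulas
$$\|(x,z)\|=\max\{|x|,|z|^{1/2}\},\qquad\rho(p,p')=\|p^{-1}p'\|$$
define a distance, which is bi-Lipschitz equivalent to the Carnot-Carath\'eodory distance. Its open and closed balls $B_{p,r}$ and $D_{p,r}$ are convex. We omit the center when it is the origin. The content $\cS^d_\infty(A)$ is the infimum of $\sum r_i^d$ over the covers of $A$ by balls $B_{p_i,r_i}$. It vanishes when $d>\dim_HA$. Euclidean Hausdorff measures are denoted by $\haus^d$.

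\begin{defi}\label{cond}
For $\lambda\in V_2^*$ let $\omega_\lambda=\lambda\circ b$. Let $\|\omega_\lambda\|_1$ and $\|\omega_\lambda\|_\infty$ be the sum and the maximum of the singular values of this skew form. The \emph{effective rank} of $\G$ is
$$\er(\G)=\min_{\lambda\ne0}\|\omega_\lambda\|_1/\|\omega_\lambda\|_\infty.$$
For $k\ge2$, we say that $\G$ is \emph{$k$-free} if $V_2$ has a scalar product such that
$$\tfrac14|\xi|\le|b\xi|\le|\xi|$$
whenever $\xi\in\Lambda_2W$ for a subspace $W\subset V_1$ of dimension at most $k$.
\end{defi}

A compact metric space has topological dimension at most one if it has finite closed covers of multiplicity at most two and arbitrarily small mesh \cite{HW}. In codimension two we use the following form of Alexandrov's criterion.

\begin{lem}\label{alex}
Let $A\subset\R^q$ be compact, with $\haus^{q-1}(A)=0$. If $H_1(U\setminus A;\Z)=0$ for every convex open set $U$, then $\dim_{\rm top}A\le q-3$.
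\end{lem}

\begin{proof}
By Alexandrov's theorem, $\dim_{\rm top}A$ is the largest $j$ such that $H^j_c(W;\Z)\ne0$ for some relatively open $W\subset A$, see \cite{Dr}. By Szpilrajn's theorem \cite{HW} it is at most $q-2$. For convex open $U$, duality gives
$$H_c^{q-2}(A\cap U)\cong H_2(U,U\setminus A)\cong H_1(U\setminus A)=0.$$
Since $H_c^{q-1}$ vanishes on all open subsets of $A$, the Mayer-Vietoris sequence and a direct limit extend this vanishing to every $W$.
\end{proof}

\subsection{Random scores}
Given finitely many real numbers, called scores, the \emph{$n$-th gap} $\Delta_n$ is the difference between the largest one and the $(n+1)$-th largest one. It is $+\infty$ if there are at most $n$ scores. The next lemma is the basic observation of \cite{MPX}.

\begin{lem}\label{gaps}
Let $w\ge2$ and $u>0$. Consider at most $w^3$ scores $ue_i-t_i$, where the $t_i$ are constants and the $e_i$ are independent standard exponential variables truncated from above at $6\log w$. Then for every Borel set $Y\subset\R^n$
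$$\Prob\big((\Delta_1,\dots,\Delta_n)\in Y\big)\le n!\,u^{-n}|Y|+w^{-3}.$$
In particular, $\Prob(\Delta_n\le r)\le(r/u)^n+w^{-3}$.
\end{lem}

\begin{proof}
The truncation changes some variable with probability at most $w^{-3}$, so we remove it. Condition on the set of the $n$ best indices and on all the other scores. By lack of memory, the $n$ best scores are then independent shifted exponential variables, each with density at most $1/u$. Ordering them costs a factor $n!$, and the passage to the gaps is unimodular.
\end{proof}

\section{Sets of codimension two}\label{seccodim}

In this section the scalar product on $V_2$ is chosen so that $|b\xi|\le|\xi|$ for all $\xi$. Let $\F=V_1\oplus\Lambda_2V_1$ be the free two step group, with its distance $\rho$. The group $SO(m)$ acts on $\F$ by isometric automorphisms, and we give it the Haar probability measure. For $U\in SO(m)$ the linear map
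$$\pi_U:\F\to\G,\qquad\pi_U(x,\xi)=(Ux,b(U\xi))$$
is a $1$-Lipschitz homomorphism. For $g\in\F$ and $R\in SO(m)$ we define unitary operators on Hilbert space valued functions $f\in L^2(\G\times SO(m))$ by
$$T_gf(p,U)=f(p\,\pi_U(g),U),\qquad T_Rf(p,U)=f(p,UR).$$
We write $\|R-I\|$ for the operator norm. In the next two lemmas, $C$ denotes absolute constants.

\begin{lem}\label{poincare}
For every positive integer $n$ there is $\Lambda(n)$ such that, if $\er(\G)\ge\Lambda(n)$, then
$$\|T_\xi f-f\|^2\le C\,\mathcal E_n(f)+\tfrac1n\|f\|^2$$
for all $f$ and all $\xi\in\Lambda_2V_1$ with $|\xi|\le8$, where
$$\mathcal E_n(f)=\sup_{x\in V_1,\ |x|\le1/n}\|T_xf-f\|^2+\sup_{\|R-I\|\le1/n}\|T_Rf-f\|^2.$$
\end{lem}

\begin{proof}
Since $m\ge\er(\G)$, we may assume $m\ge5$. The Fourier transform in the variable $z$ decomposes $f(\cdot,U)$ into functions $f_{\lambda,U}\in L^2(V_1)$, with $\lambda\in V_2^*$. Right translations act on them through a unitary representation $\Pi_\lambda$ of $\G$ such that $\Pi_\lambda(z)=e^{i\lambda(z)}$ for $z\in V_2$. Put
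$$\mu_\lambda(U)=\|f_{\lambda,U}\|,\qquad\phi_\lambda(U)=|e^{i\omega_\lambda(U\xi)}-1|^2\le4.$$
By Plancherel's theorem,
\begin{equation}\label{planch}
\|T_\xi f-f\|^2=\iint\phi_\lambda(U)\,\mu_\lambda(U)^2\,dU\,d\lambda.
\end{equation}

STEP 1. Consider the frequencies with $\|\omega_\lambda\|_1\ge2mn^2$. By polar decomposition, $\omega_\lambda(x,y)=\langle JPx,y\rangle$ with $J$ orthogonal and $P\ge0$. Let $v$ be uniform on the unit sphere of $V_1$. The variable $\omega_\lambda(v,Jv)=\langle Pv,v\rangle$ has mean $\|\omega_\lambda\|_1/m\ge2n^2$, and its second moment is at most three times the square of its mean. By the Paley-Zygmund inequality it is at least $n^2$ with probability at least $1/12$. Let $y=\sqrt s\,v$, where $s$ is independent of $v$ and uniform in $[0,n^{-2}]$. Then
$$\E\,|e^{i\omega_\lambda(y,Jy)}-1|^2\ge(1-\sin1)/6.$$
The commutator of $\Pi_\lambda(y)$ and $\Pi_\lambda(Jy)$ is the scalar $e^{i\omega_\lambda(y,Jy)}$, hence
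$$|e^{i\omega_\lambda(y,Jy)}-1|\,\mu_\lambda(U)\le2\|(\Pi_\lambda(y)-1)f_{\lambda,U}\|+2\|(\Pi_\lambda(Jy)-1)f_{\lambda,U}\|.$$
The vectors $y$, $Jy$ and $Uy$ have the same law. Therefore
$$\mu_\lambda(U)^2\le C\,\E\|(\Pi_\lambda(Uy)-1)f_{\lambda,U}\|^2,$$
and these frequencies contribute at most $C\,\E\|T_yf-f\|^2\le C\mathcal E_n(f)$ to \eqref{planch}.

STEP 2. For the other frequencies we have
$$|\omega_\lambda|^2\le\|\omega_\lambda\|_1\|\omega_\lambda\|_\infty\le4m^2n^4/\er(\G).$$
Schur's orthogonality relations give
\begin{equation}\label{schur}
\int\phi_\lambda\,dU\le\int\omega_\lambda(U\xi)^2\,dU=\frac{|\omega_\lambda|^2|\xi|^2}{\binom m2}\le\frac{Cn^4}{\er(\G)}.
\end{equation}
We must prevent $\mu_\lambda$ from concentrating where $\phi_\lambda$ is large. Give $SO(m)$ the bi-invariant metric for which the elementary skew matrices are orthonormal. Its Ricci curvature is $(m-2)/2$. By the hypercontractivity theorem of Bakry-\'Emery and Gross \cite[Chapter 5]{BGL}, the heat operator $P_t=e^{t\Delta}$ is a contraction from $L^2$ to $L^\nu$ when $\nu\le1+e^{(m-2)t}$. We take $t=1/(mn^2)$ and $\nu=1+e^{1/(2n^2)}>2$. Write $P_t\mu(U)=\E\,\mu(UR_t)$, where $R_t$ is the Brownian motion. H\"older's inequality yields
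\begin{equation}\label{hyper}
\int\phi_\lambda\mu_\lambda^2\,dU\le8\,\E\|\mu_\lambda(\cdot\,R_t)-\mu_\lambda\|_2^2+2\|\phi_\lambda\|_{\nu/(\nu-2)}\|\mu_\lambda\|_2^2.
\end{equation}
By \eqref{schur} and $\phi_\lambda\le4$, we have $2\|\phi_\lambda\|_{\nu/(\nu-2)}\le1/n$ once $\er(\G)$ is large in terms of $n$. The first term on the right of \eqref{hyper}, integrated in $\lambda$, is at most $8\,\E\|T_{R_t}f-f\|^2$.

STEP 3. Every rotation $R$ is the $j$-th power of a rotation within $1/n$ of the identity, for some $j\le1+2n\|R-I\|$. Thus
$$\E\|T_{R_t}f-f\|^2\le\E\big(1+2n\|R_t-I\|\big)^2\,\mathcal E_n(f).$$
For unit vectors $v,v'$, the function $\langle Rv,v'\rangle$ on $SO(m)$ has gradient bounded by $1$ and Laplacian bounded by $m$. So $\langle(R_t-I)v,v'\rangle$ is the sum of a drift bounded by $mt$ and of a martingale with quadratic variation at most $2t$. Letting $v,v'$ range in a $1/4$-net of the sphere with at most $9^m$ points, we get
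$$\Prob\big(\|R_t-I\|>2(n^{-2}+s)\big)\le81^me^{-mn^2s^2/4}.$$
Hence $\E\|R_t-I\|^2\le C/n^2$, and the lemma follows.
\end{proof}

Let $O\subset\G$ be open. If $T$ is an integral combination of triangles of $\F$, we set
$$c_T(p,U)=[\,p\,\pi_U(\partial T)\,]\in H_1(O;\Z).$$
We use this only in regions where the complement of $O$ is $\haus^{q-1}$-negligible. Almost every left translate of a segment misses a negligible set. So in these regions $c_T$ is defined almost everywhere, is additive in $T$, and is unchanged by subdivision. Moreover,
\begin{equation}\label{equiv}
c_T(p\,\pi_U(g),U)=c_{gT}(p,U),\qquad c_T(p,UR)=c_{RT}(p,U).
\end{equation}
For a bounded open set $\Omega\subset\G$, let $N(T,\Omega)$ be the measure of $\{c_T\ne0\}$ in $\Omega\times SO(m)$. It is subadditive in $T$. We put
$$h(r,\Omega)=\sup\{N(\tau,\Omega):\ \tau\subset D_r\subset\F\text{ is a triangle}\}$$
and we denote by $\Omega_s$ the open $s$-neighbourhood of $\Omega$.

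\begin{lem}\label{recursion}
For every $\ep\in(0,1)$ there are $\Lambda$ and $\eta\in(0,1/2)$ with the following property. Assume that $\er(\G)\ge\Lambda$, that $\haus^{q-1}(\Omega_{11r}\setminus O)=0$, and that
$$h(s,\Omega_{10r})\le Hs^{2+\ep}\qquad\text{for all }s\in[\eta r,r/2].$$
Then $h(r,\Omega)\le\frac12Hr^{2+\ep}$.
\end{lem}

\begin{proof}
After a dilation we have $r=1$. We will choose large integers $n_1,n_2,n$ depending only on $\ep$, and then $\Lambda=\Lambda(n)$. The number $\eta$ is taken smaller than the finitely many scales at which the hypothesis is used.

STEP 1: small perturbations. Let $\tau\subset D_3$ be a triangle whose vertices lie within $s\in[\eta,1/2]$ of one of them. By \eqref{equiv} and the right invariance of the measure,
\begin{equation}\label{small}
N(\tau,\Omega_5)\le h(s,\Omega_{10})\le Hs^{2+\ep}.
\end{equation}
On $D_3$ the distance $\rho$ is at most $C$ times the square root of the Euclidean distance. Subdividing into a bounded number of pieces, we obtain $N(\tau,\Omega_5)\le CH$ for every triangle $\tau\subset D_3$.

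Now let $\tau,\tau'\subset D_3$ have corresponding vertices at Euclidean distance at most $C/n$. Divide each edge into $n$ equal parts and join corresponding points. Then $\partial\tau-\partial\tau'$ bounds a sum of $6n$ triangles of Euclidean diameter at most $C/n$, and \eqref{small} gives
\begin{equation}\label{thin}
N(\tau-\tau',\Omega_5)\le CHn^{-\ep/2}.
\end{equation}

STEP 2: vertical translations. We claim that
\begin{equation}\label{vert}
N(\xi\tau-\tau,\Omega)\le CHn^{-\ep/2}\qquad\text{if }\tau\subset D_2,\ \xi\in\Lambda_2V_1,\ |\xi|\le8.
\end{equation}
Let $e$ map $H_1(O;\Z)$ into a Hilbert space, sending $0$ to $0$ and the other classes to orthonormal vectors. Then $1\le|e(\gamma)-e(\gamma')|^2\le2$ for $\gamma\ne\gamma'$. Take a $1$-Lipschitz function $\varphi:\G\to[0,1]$ which equals $1$ on $\Omega_3$ and vanishes outside $\Omega_4$, and set
$$f(p,U)=\varphi(p)\,e(c_\tau(p,U)).$$
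By Step 1, $\|f\|^2\le CH$. If $|x|\le1/n$ and $\|R-I\|\le1/n$, then \eqref{thin} applies to $\tau'=x\tau$ and to $\tau'=R\tau$. The translation by $x$ changes $\varphi$ by at most $1/n$. So \eqref{equiv} gives $\mathcal E_n(f)\le CHn^{-\ep/2}$. For $p\in\Omega$ we have $\varphi(p)=\varphi(p\,\pi_U(\xi))=1$, hence \eqref{vert} follows from Lemma~\ref{poincare}.

STEP 3: vertical triangles. Call a triangle \emph{vertical} if two of its vertices have the same component in $V_1$. Let $\tau\subset D_2$ be vertical, and divide it into $n_2^2$ equal triangles by lines parallel to its sides. The pieces fall into at most $2n_2$ families, each formed by vertical translates of one triangle by vectors of length at most $8$. If $c_\tau\ne0$, then either one of these representatives has nonzero class, or some piece has a class different from that of its representative. By \eqref{small} and \eqref{vert},
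\begin{equation}\label{verttri}
N(\tau,\Omega)\le CH\big(n_2^{-\ep/2}+n_2^2\,n^{-\ep/2}\big).
\end{equation}

STEP 4: conclusion. Divide an arbitrary triangle $\tau\subset D_1$ into $n_1^2$ equal triangles. Let $g_j=(x_j,\xi_j)$, $j=0,1,2$, be the vertices of one of them. For $j=1,2$, replace $g_j$ with $g_0\cdot(x_j-x_0,0)$. The new vertex has the same component $x_j$, lies in $D_2$, and is within $2/n_1$ of $g_0$. Each replacement changes the boundary of the triangle by the boundaries of two vertical triangles. From \eqref{small} and \eqref{verttri} we get
$$N(\tau,\Omega)\le CH\big(n_1^{-\ep}+n_1^2\,n_2^{-\ep/2}+n_1^2\,n_2^2\,n^{-\ep/2}\big).$$
Choosing $n_1$, $n_2$ and $n$ in this order, we make the right-hand side at most $H/2$.
\end{proof}

\begin{pro}\label{linking}
Let $\er(\G)\ge\Lambda$ as in Lemma~\ref{recursion} and let $d=Q-2-\ep$. There is $K=K(\G,\ep)$ with the following property. Let $O$ be open and assume that $A=D_{p_0,Kr}\setminus O$ satisfies $\haus^{q-1}(A)=0$. Choose three points of $B_{p_0,r}$ independently and uniformly. Then the boundary of their triangle lies in $O$ almost surely, and it is nonzero in $H_1(O;\Z)$ with probability at most $Kr^{-d}\cS_\infty^d(A)$.
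\end{pro}

\begin{proof}
Constants now depend on $\G$ and $\ep$. Suppose first that $A=D_{30}\setminus O$ is $\haus^{q-1}$-negligible. Cover it by finitely many balls $B_{p_i,r_i}$ and put $\Sigma=\sum r_i^d$. We claim that
\begin{equation}\label{top}
h(1,B_1)\le C\Sigma.
\end{equation}
We may assume $r_i<1$ for all $i$. For $0<r\le1$ define
$$\Omega(r)=B_{21-20r}\setminus\bigcup_{r_i\ge r}D_{p_i,r_i+20r},\qquad g(r)=r^{-2-\ep}\,h(r,\Omega(r)).$$
If $r\le\min r_i$, then all the triangles involved in $g(r)$ lie in $O$, so $g(r)=0$. If $s\in[\eta r,r/2]$, then
$$\Omega(r)_{10r}\subset\Omega(s)\cup\bigcup_{s\le r_i<r}D_{p_i,21r_i}.$$
The last union has measure at most $C\sum_{r_i<r}r_i^Q\le Cs^{2+\ep}\Sigma$. Lemma~\ref{recursion} gives
$$g(r)\le\tfrac12\Big(\sup_{s\le r/2}g(s)+C\Sigma\Big).$$
By induction on dyadic ranges of $r$ we find $g\le C\Sigma$, which proves \eqref{top}.

Average the estimate $N(\tau,B_1)\le C\Sigma$ over the triangles $\tau=(0,g_1,g_2)$, where $g_1,g_2$ are independent and uniform in $D_1\subset\F$. The law of $\pi_U(g_j)$ does not depend on $U$. Its density is bounded below near the origin, because $\pi_U$ is a linear surjection. Hence, for $p$ uniform in $B_1$, the triple $(p,p\,\pi_U(g_1),p\,\pi_U(g_2))$ has density bounded below on $(B_{r_0})^3$ for some $r_0>0$. This proves the statement for $p_0=0$ and $r=r_0$. The general case follows by translation and dilation.
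\end{proof}

\begin{proof}[Proof of Theorem~\ref{codim}]
Assume $\dim_HA<d=Q-2-\ep$. A ball of radius $r\le1$ which meets $A$ is covered by $Cr^{-m}$ Euclidean balls of radius $r^2$. Since $2(q-1)-m=Q-2$, it follows that $\haus^{q-1}(A)=0$.

Let $U$ be convex and open, and put $O=U\setminus A$. By Proposition~\ref{linking}, every point of $U$ has a neighbourhood in which almost every triangle has boundary null-homologous in $O$. A loop in $O$ extends to a continuous map of a disc into $U$. Triangulate the disc finely and move the images of the vertices slightly and generically. The resulting boundary polygon is homotopic to the loop in $O$, and it is a sum of null-homologous boundaries of triangles. Thus $H_1(O;\Z)=0$, and Lemma~\ref{alex} gives $\dim_{\rm top}A\le q-3$.
\end{proof}

\section{Sets of dimension two}\label{secsurf}

In this section $V_2$ carries the scalar product from the definition of a $k$-free group. We work in a quotient $M=\Gamma\backslash\G$ by a discrete subgroup, with the quotient distance $\rho$. Let $\iota(M)$ be the infimum of $\rho(p,\gamma p)$ over $p\in\G$ and nontrivial $\gamma\in\Gamma$, so that $\iota(\G)=\infty$. Balls of radius less than $\iota(M)/4$ lift isometrically to $\G$. We say that a map \emph{resolves} a set if it takes at most two values on it. No continuity is required.

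\begin{defi}\label{adm}
An exponent $a\in[0,3)$ is \emph{admissible} if there are $L\ge2$ and $k$ with the following property. For every $k$-free group, every quotient $M$, every finite $S\subset M$ and every $0<r\le\iota(M)/(100L)$, there are a random map $\kappa:M\to M$ and a random subset $S'\subset S$ such that
\begin{itemize}
\item[(i)] $\Prob(s\in S')\le L^{-a}$ for every $s\in S$;
\item[(ii)] $\kappa$ moves points by at most $(L-1)r$ and is the identity outside $\bigcup_{s\in S}B_{s,2r}$;
\item[(iii)] for every $s\in S$, either $\kappa$ resolves $B_{s,2r}$, or $B_{s,r}\subset B_{s',Lr}$ for some $s'\in S'$.
\end{itemize}
We call $(\kappa,S')$ a \emph{reduction} of $S$ at radius $r$.
\end{defi}

The exponent $0$ is admissible, with $\kappa$ the identity and $S'=S$. Our goal is to reach every $a<3$. We first iterate reductions up to a scale which varies from point to point.

\begin{lem}\label{variable}
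Let $a,L,k,M,S$ be as in Definition~\ref{adm} and let $\sigma:M\to[1,\infty)$ be $1$-Lipschitz, with $\sigma\le\iota(M)/10$. There are a random map $\hat\kappa:M\to M$ and a random set $\hat S\subset S$ such that
$$\Prob(s\in\hat S)\le\big(10L/\sigma(s)\big)^a,\qquad\rho(p,\hat\kappa(p))\le\sigma(p),$$
and each ball $B_{s,1}$, $s\in S$, is resolved by $\hat\kappa$ or contained in $B_{s',\sigma(s')}$ for some $s'\in\hat S$.
\end{lem}

\begin{proof}
Start with $S_0=S$ and $\kappa_0={\rm id}$. At stage $j$, move to $\hat S$ the points $s\in S_j$ with $\sigma(s)<10L^{j+1}$. Take a reduction $(\kappa,S_{j+1})$ of the remaining points at radius $L^j$ and put $\kappa_{j+1}=\kappa\circ\kappa_j$. The process stops after finitely many stages, and $\hat\kappa$ is the last map.

By induction $\kappa_j$ moves points by at most $L^j$, so $\kappa_j(B_{s,L^j})\subset B_{s,2L^j}$. By (iii), each original ball is therefore either resolved in the end, or contained in $B_{s',L^j}$ for some $s'$ which entered $\hat S$ at stage $j$. For a given $s'$, this stage can only be the least $j$ with $\sigma(s')<10L^{j+1}$. It satisfies $L^j\le\sigma(s')$, and $s'$ survives until then with probability at most $L^{-aj}$.

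Finally, suppose that the image of $p$ is moved for the last time at stage $j$. Then $p$ is within $3L^j$ of a point where $\sigma\ge10L^{j+1}$. So $\sigma(p)\ge L^{j+1}\ge\rho(p,\hat\kappa(p))$.
\end{proof}

The next lemma is the only place where the freeness of $\G$ is used. The symbol $\lesssim$ denotes an inequality up to a factor $C(\log w)^C$, where $C$ is independent of $w$, $\G$, $M$ and $S$.

\begin{lem}\label{coloring}
Fix $0\le a<3$ and $0<\beta<\alpha<1$. For a sufficiently large integer $w$ put
$$t=w^\beta,\qquad u=w^\alpha,\qquad R=100\,w\log w.$$
Let $\G$ be $w^3$-free, let $\iota(M)\ge100R$, and let $S\subset M$ be a finite set with $\#(S\cap D_{s,R})\le w^3$ for all $s\in S$. There are a random map $\chi:S\to S$, moving points by at most $R$, and a random $1$-Lipschitz function $\sigma:M\to[1,u]$, such that for every $s\in S$
\begin{equation}\label{colest}
\E\big[\sigma(s)^{-a}\,\mathbf 1_{\mathcal B_s}\big]\lesssim\frac1{w^2t}+\frac{u^{3-a}}{w^3}+\frac{t^{3-a}}{w^2u}.
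\end{equation}
Here $\mathcal B_s$ is the event that $\chi$ does not resolve $X_s=S\cap B_{s,6\sigma(s)}$.
\end{lem}

\begin{proof}
Take independent random variables: $e_i,e_i',e_i''$ for $i\in S$, truncated exponential as in Lemma~\ref{gaps}; $\theta$, uniform in $[1,2]$; and $\psi_0$, uniform in $\R/2\pi\Z$. Ties are broken by a fixed ordering of $S$.

STEP 1: three families of scores. Assign $p\in S$ to the index $i$ which maximizes $we_i-\rho(i,p)$. This divides $S$ into \emph{clusters}. Each has radius at most $6w\log w$, hence at most $w^3$ points. For $g\in M$, let $c(g)\in S$ maximize the \emph{color score}
$$we_i'-\max\{w,\rho(i,g)\}.$$
Color scores are $1$-Lipschitz in $g$, and they change by at most $|z|/w$ when $g$ is multiplied by $z\in V_2$. For both families, at a point within $w$ of $s\in S$, only indices in $D_{s,R}$ can come within $w$ of the best score. So Lemma~\ref{gaps} applies to gaps smaller than $w$.

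Lift each cluster $P$ to $\G$, translate it so that it contains the origin, and write its points as $p=(x_p,z_p)$. For $j,p\in P$ define the \emph{column score} and its deficit by
$$v_j(p)=ue_j''-\frac{|x_p-x_j|^2}{u\log w},\qquad d_j(p)=\max_{i\in P}v_i(p)-v_j(p).$$
Suppose that $d_j(p)\le u$. Since $v_p(p)\ge0$, we have $|x_p-x_j|\le3u\log w$. Hence, for $p'\in P$ with $\rho(p,p')\le u$,
\begin{equation}\label{lip}
|v_j(p')-v_j(p)|\le7\rho(p,p'),\qquad d_j(p')\le d_j(p)+14\rho(p,p').
\end{equation}
Call $j$ a \emph{candidate} at $p$ if $d_j(p)\le4t$. Let $p^j=p\cdot(x_j-x_p,0)$. In Step 3 we will select a candidate $j(p)$ and put
$$\chi(p)=c\big(p^{j(p)}\big).$$
Any such map moves points by at most $R$.

STEP 2: the function $\sigma$. Call $X\subset S$ \emph{plain} if it lies in one cluster and $p\mapsto c(p^j)$ is constant on $X$ whenever $j$ is a candidate at some point of $X$. Call $X$ \emph{simple} if its points have at most three candidates in total. Both properties pass to subsets. Let $\varrho_1(p)$ and $\varrho_2(p)$ be the suprema of the radii $r\le u$ such that $S\cap B_{p,r}$ is plain and simple, respectively. These functions are $1$-Lipschitz on $M$. With $u_0=u/100$ and $c_0=10^{-3}$, define
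\begin{equation}\label{sigma}
\sigma=\max\big\{1,\ c_0(\theta u_0-\varrho_1),\ c_0(\theta t-\varrho_2)\big\}.
\end{equation}
Then $\sigma$ is $c_0$-Lipschitz and $6\sigma\le u_0/2$. If $\sigma(s)<c_0u_0/2$, then $\varrho_1(s)>u_0/2$ and $X_s$ is plain. In the same way, $X_s$ is simple if $\sigma(s)<c_0t/2$.

STEP 3: the helices. For a triple $J=\{j_0<j_1<j_2\}$ in a cluster $P$ put
$$F(p)=\sum_{\nu=0}^2v_{j_\nu}(p)\,e^{2\pi i\nu/3}\in\mathbb C.$$
The terms $|x_p|^2$ cancel, so $F$ is an affine function of $x_p$. Let $F_0$ be its linear part. The score $v_{j_\nu}$ is largest among the three when $\arg F$ lies in the closed arc $I_\nu$ of length $2\pi/3$ centered at $2\pi\nu/3$. If $\Delta_1\le\Delta_2$ are the gaps of the three scores, then
\begin{equation}\label{modF}
|F|^2=\Delta_1^2-\Delta_1\Delta_2+\Delta_2^2\ge\tfrac34\Delta_2^2.
\end{equation}
The vectors $x_p$, $p\in P$, span a space of dimension at most $w^3$. By freeness there is $\lambda\in V_2^*$ with $|\lambda|\le4\|F_0\|^2$ such that $\lambda([x,y])=\im\big(\overline{F_0(x)}F_0(y)\big)$ on this space. Define the phase
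$$\psi(p)=\psi_0+t^{-2}\big(2\lambda(z_p)+\im(\overline{F(0)}F(p))\big).$$
If $p$ and $p'=p\cdot(y,\zeta)$ belong to $P$, the group law gives
\begin{equation}\label{phase}
\psi(p')-\psi(p)=t^{-2}\big(2\lambda(\zeta)+\im(\overline{F(p)}F(p'))\big).
\end{equation}
Let $\varphi$ be the truncation to $[0,1]$ of $1-(|F|-t)/\min\{t,10^4\sigma\}$, and set
$$\Theta_J=\arg F+\varphi\,\{\psi-\arg F\}\in\R/2\pi\Z,$$
where $\{\cdot\}$ is the representative in $(-\pi,\pi]$. Thus $\Theta_J=\psi$ where $|F|\le t$, which also defines it where $F=0$, and $\Theta_J=\arg F$ where $|F|\ge2t$.

If $p$ has at most two candidates, let $j(p)$ be the best one. Otherwise let $J$ consist of the three best ones, and let $j(p)=j_\nu$ for some $\nu$ with $\Theta_J(p)\in I_\nu$. This completes the definition of $\chi$.

STEP 4: when three colors meet. Fix $s$ and write $\Delta_n$ for the gaps of the column scores at $s$. If $X_s$ is plain and $\mathcal B_s$ occurs, then $j(\cdot)$ takes at least three values on $X_s$. By \eqref{lip},
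\begin{equation}\label{crude}
\Delta_2\le4t+84\,\sigma(s).
\end{equation}

Suppose now that $\mathcal B_s$ occurs and $\sigma(s)\le c_1t$, where $c_1$ is a small absolute constant. Then $X_s$ is plain and simple, so its candidates form a triple $J$. For every $p\in X_s$, the equality $j(p)=j_\nu$ implies $\Theta_J(p)\in I_\nu$. Indeed, if some element of $J$ is not a candidate at $p$, then $|F(p)|\ge2t$ by \eqref{modF}, and $j(p)$ is the best index. So $\Theta_J(X_s)$ meets all three arcs. We claim that this forces
\begin{equation}\label{fine}
\big||F(s)|-t\big|\le2\cdot10^4\,\sigma(s),\qquad
{\rm dist}\big(\psi(s)-\arg F(s),\pi\big)\le C\sigma(s)^2/t^2.
\end{equation}

Since $|x_s-x_j|\le3u\log w$ for $j\in J$, we have $\|F_0\|\le21$ and $|\lambda|\le C$. Hence $|F-F(s)|\le126\,\sigma(s)$ on $X_s$. If the first inequality in \eqref{fine} fails, there are two cases. Either $|F|\le t$ and $\Theta_J=\psi$ on all of $X_s$, or $|F|\ge t$ and $\Theta_J=\arg F$ on all of $X_s$. In both cases $\Theta_J$ varies by at most $C\sigma(s)/t$, using \eqref{phase} in the first one, and it cannot meet three arcs.

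So the first inequality holds. For $p\in X_s$, the increment $\vartheta$ of $\arg F$ from $s$ to $p$ is $O(\sigma(s)/t)$, and
$$\im\big(\overline{F(s)}F(p)\big)=|F(s)||F(p)|\sin\vartheta=t^2\vartheta+O(\sigma(s)^2).$$
By \eqref{phase}, the difference $\psi-\arg F$ varies by at most $C\sigma(s)^2/t^2$ on $X_s$. If the second inequality fails, the same is true of $\{\psi-\arg F\}$. Also $|\varphi-\varphi(s)|\le1/40$ on $X_s$, because $\sigma$ is $c_0$-Lipschitz. For small $c_1$ the set $\Theta_J(X_s)$ then lies in an arc of length $1$, which is again impossible. This proves \eqref{fine}. By \eqref{fine} and \eqref{modF}, all elements of $J$ are candidates at $s$, so $J$ consists of the three best indices at $s$.

For $r=1,2,4,\dots$ up to $u$, define an event $\cJ_r$ as follows. If $2r>c_0u_0/2$, it is the sure event. If $c_1t<2r\le c_0u_0/2$, it is \eqref{crude} with $2r$ in place of $\sigma(s)$. If $2r\le c_1t$, it is \eqref{fine} for the three best indices at $s$, with $2r$ in place of $\sigma(s)$. We have shown that $\mathcal B_s$ and $r\le\sigma(s)<2r$ imply $\cJ_r$. These events do not involve $\theta$ or the $e_i'$. Conditionally on the clusters, Lemma~\ref{gaps}, formula \eqref{modF} and the uniformity of $\psi_0$ give
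\begin{equation}\label{junction}
\Prob(\cJ_1)\lesssim\frac1{u^2t},\qquad
\Prob(\cJ_r)\lesssim\frac{r^2}{u^2},\qquad
\Prob(\cJ_r\cap\{\Delta_3\le46t\})\lesssim\frac{r^2t}{u^3},
\end{equation}
the last one for $r\le t$. Indeed, \eqref{crude} confines $(\Delta_1,\Delta_2)$ to a region of area $Cr^2$. The first condition in \eqref{fine} confines it to a region of area $Crt$, and the second one has conditional probability at most $Cr^2/t^2$.

STEP 5: the color scores. Let $\cT$ be the event that the second gap of the color scores at $s$ is at most $8u\log w$. The points $p^{j(p)}$, $p\in X_s$, lie within $4u\log w$ of $s$, so $\mathcal B_s\subset\cT$. Let $\cJ$ be an event which does not involve $\theta$ or the $e'_i$, with probability at most $\pi_0$ conditionally on the clusters. We claim that
\begin{equation}\label{joint}
\Prob(\cJ\cap\cT)\lesssim\pi_0\frac{u^2}{w^2},\qquad
\Prob\big(\cJ\cap\cT\cap\{\varrho_1(s)\le2u_0\}\big)\lesssim\pi_0\frac{u^3}{w^3}+w^{-3}.
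\end{equation}
The first bound follows from independence and Lemma~\ref{gaps}. For the second, note that $\varrho_1(s)\le2u_0$ implies that $Y=S\cap B_{s,3u_0}$ is not plain. The set $Y$ meets two clusters with probability $\lesssim u/w$, so this case contributes $\lesssim\pi_0u^3/w^3$.

Otherwise, by \eqref{lip}, the map $p\mapsto c(p^j)$ is not constant on $Y$ for some $j$ with $d_j(s)\le u/2$. By Lemma~\ref{gaps}, outside an event of probability $2w^{-3}$, at most $\lceil5\log w\rceil$ indices satisfy $d_j(s)\le u/2$. Condition on everything except the $e_i'$ and fix one of them. The points $p^j$, $p\in Y$, have the same horizontal component and lie within $Cu\log w$ of $s$. Thus they differ by vertical vectors of length $\lesssim u^2$. So the first gap of the color scores at $s^j$ must be $\lesssim u^2/w$, and on $\cT$ the second gap at $s^j$ is $\lesssim u$. By Lemma~\ref{gaps} this has probability $\lesssim u^3/w^3$, and \eqref{joint} follows.

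STEP 6: summation. We split the expectation in \eqref{colest} according to the term which attains the maximum in \eqref{sigma} at $s$, and we use \eqref{junction} and \eqref{joint}.

If $\sigma(s)=1$, the contribution is at most $\Prob(\cJ_1\cap\cT)\lesssim1/(w^2t)$.

If $\sigma(s)=c_0(\theta u_0-\varrho_1(s))\in[r,2r)$, then $\varrho_1(s)\le2u_0$. Moreover $\theta$ lies in an interval of length $Cr/u$ determined by the other variables. The contribution is
$$\lesssim r^{-a}\,\frac ru\,\Big(\frac{r^2}{u^2}\,\frac{u^3}{w^3}+w^{-3}\Big)\lesssim\frac{u^{3-a}}{w^3}.$$

If $\sigma(s)=c_0(\theta t-\varrho_2(s))\in[r,2r)$, then $r\le t$, $\varrho_2(s)\le2t$ and $\varrho_1(s)>u_0/2$. So $S\cap B_{s,3t}$ lies in one cluster and is not simple, which gives $\Delta_3\le46t$ by \eqref{lip}. Now $\theta$ lies in an interval of length $Cr/t$, and the contribution is
$$\lesssim r^{-a}\,\frac rt\,\frac{r^2t}{u^3}\,\frac{u^2}{w^2}\le\frac{t^{3-a}}{w^2u}.$$
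There are $O(\log w)$ values of $r$, so \eqref{colest} follows.
\end{proof}

\begin{lem}\label{boot}
Every $a\in[0,3)$ is admissible.
\end{lem}

\begin{proof}
Let $a$ be admissible with constants $L,k$, and put $\gamma=3-a$. We show that every nonnegative $a'<a+\gamma^3/16$ is admissible. Since $0$ is admissible, this proves the lemma.

Take $\alpha=1-\gamma^2/16$, $\beta=1-\gamma/4$ and $w$ large. In the notation of Lemma~\ref{coloring}, the new constants will be $L'=10R$ and $k'=w^3\ge k$. After a dilation we may assume $r=1/2$, so that $\iota(M)\ge500R$.

Call $s\in S$ \emph{heavy} if $\#(S\cap D_{s,R})>w^3$. Choose a maximal disjoint family of balls $D_{s,R}$ with heavy centers. From each of them, put a uniformly chosen point of $S$ into $S'$. Every point is chosen with probability at most $w^{-3}$, and every heavy point is within $3R$ of $S'$. So (iii) holds for heavy points.

Apply Lemma~\ref{coloring} to the set $S_*$ of the other points. Conditionally on its outcome $(\chi,\sigma)$, apply Lemma~\ref{variable} to $S_*$ and $\sigma$. Let $\nu:M\to S_*$ be a nearest point map. Define $\kappa=\chi\circ\nu\circ\hat\kappa$ on $\bigcup_{s\in S_*}B_{s,1}$ and $\kappa={\rm id}$ elsewhere. It moves points by at most $R+2u+1$, so (ii) holds. Add to $S'$ all $s'\in\hat S$ for which $\mathcal B_{s'}$ occurs.

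Let $s\in S_*$ and suppose that $\hat\kappa$ does not resolve $B_{s,1}$. Then $B_{s,1}\subset B_{s',\sigma(s')}$ for some $s'\in\hat S$. It follows that $\hat\kappa(B_{s,1})\subset B_{s',3\sigma(s')}$ and $\nu(\hat\kappa(B_{s,1}))\subset X_{s'}$. So either $\kappa$ resolves $B_{s,1}$ or $s'\in S'$, and (iii) holds. Finally, \eqref{colest} gives
$$\Prob(s\in S')\lesssim w^{-3}\big(w^{\gamma/4}+w^{\gamma-\gamma^3/16}+w^{\gamma-3\gamma^2/16}\big)\le3\,w^{-a-\gamma^3/16},$$
because $\gamma\le3$. For large $w$ this implies (i) with $L'$ and $a'$.
\end{proof}

\begin{pro}\label{width}
Let $0<a<3$, let $L,k$ be the corresponding constants, and let $\G$ be $k$-free. Let $A\subset M$ be compact, with $\cS^a_\infty(A)<\delta^a$ and $100L^2\delta\le\iota(M)$. Then $A$ has a finite closed cover of multiplicity at most two by sets of diameter at most $2L^2\delta$.
\end{pro}

\begin{proof}
Cover $A$ by finitely many balls $B_{p_i,r_i}$ whose radii are integer powers of $L$, with $\sum r_i^a<(L\delta)^a$. We construct maps $\kappa_j$, moving points by at most $L^j$, and finite sets $S_j$ such that
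$$L^{ja}\,\#S_j\le\sum_{r_i\le L^j}r_i^a$$
and each ball with $r_i\le L^j$ is resolved by $\kappa_j$ or contained in $B_{s,L^j}$ for some $s\in S_j$.

For $L^j<\min r_i$ we take the identity and the empty set. If $L^j<L\delta$, take an outcome $(\kappa,S')$ of a reduction of $S_j$ at radius $L^j$ with $\#S'\le L^{-a}\#S_j$. Then
$$\kappa_{j+1}=\kappa\circ\kappa_j,\qquad S_{j+1}=S'\cup\{p_i:r_i=L^{j+1}\}$$
have the required properties. At the first $j$ with $L^j\ge L\delta$ the set $S_j$ is empty, so $\kappa_j$ resolves every ball of the cover. The closures of the level sets of $\kappa_j|_A$ form the desired cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surf}]
If $\dim_HA<3-\ep$, then Proposition~\ref{width} applies with $M=\G$, $a=3-\ep$ and every $\delta>0$. Hence $\dim_{\rm top}A\le1$.
\end{proof}

\section{Applications to random groups and nilmanifolds}

Both of our hypotheses follow from the restricted isometry property for matrices of low rank, see \cite{CP}. We recall the argument in the form we need.

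\begin{lem}\label{rip}
There is an absolute constant $C$ with the following property. Let $k$ be even, let $P$ be the orthogonal projection onto a random subspace of $\Lambda_2\R^m$ of dimension $\ell\ge Ckm$, and put $\tilde P=\big(\binom m2/\ell\big)^{1/2}P$. Then, with probability at least $1-e^{-m}$,
\begin{equation}\label{ripeq}
\tfrac12|\xi|<|\tilde P\xi|<2|\xi|\qquad\text{for all }\xi\ne0\text{ of rank at most }k.
\end{equation}
\end{lem}

\begin{proof}
The set of unit $2$-vectors of rank at most $k$ has a $1/10$-net with at most $e^{C'km}$ elements \cite[Lemma 3.1]{CP}. By concentration on the sphere, a fixed unit vector satisfies $0.9\le|\tilde P\xi|\le1.1$ except with probability $2e^{-c\ell}$. So these bounds hold on the whole net with the required probability. A $2$-vector of rank at most $2k$ is an orthogonal sum of two of rank at most $k$. Hence the maximum $\mu$ of $|\tilde P\xi|$ on our set satisfies $\mu\le1.1+\sqrt2\mu/10$, so $\mu<1.3$. The minimum is at least $0.9-\sqrt2\mu/10>0.7$.
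\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
If \eqref{ripeq} holds for $V_2$, then $\G$ is $k$-free, after rescaling the scalar product of $V_2$.

Suppose that \eqref{ripeq} holds for $V_2^\perp$. The forms $\omega_\lambda$ correspond to the elements $\omega\in V_2$, which form the kernel of $\tilde P$. Write $\omega=\omega_0+\omega_1+\cdots$ by grouping its singular values, in decreasing order, in blocks of $k$. Then $|\omega_{j+1}|\le\|\omega_j\|_1/\sqrt k$ and $\tilde P\omega_0=-\sum_{j\ge1}\tilde P\omega_j$. Therefore
$$\|\omega\|_\infty\le|\omega_0|\le4\sum_{j\ge1}|\omega_j|\le4\|\omega\|_1/\sqrt k,$$
that is, $\er(\G)\ge\sqrt k/4$. Taking $k$ large in terms of $\ep$, we obtain both lower bounds.

It remains to compute the degrees. A homogeneous subgroup $W_1\oplus W_2$ has degree and Hausdorff dimension $\dim W_1+2\dim W_2$. A horizontal and a vertical vector span a subgroup of degree $3$, and a $2$-free group has no commutative horizontal plane. So $s_2=3$ in (ii). If $W_1$ has codimension two in $V_1$, then $W_1\oplus V_2$ has degree $Q-2$. Any other homogeneous subgroup of codimension two would yield a nonzero $\omega_\lambda$ vanishing on a hyperplane. Such a form has rank two, which is excluded by $\er(\G)>2$. So $s_{q-2}=Q-2$ in (i).
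\end{proof}

\begin{rem}
The ranges in Theorem~\ref{generic} are optimal up to the constant. If $\ell\le m-2$, then every $x\in V_1$ commutes with an independent horizontal vector, so $d_2=2$. If $\ell\ge\binom m2-m+2$, then some nonzero $\omega_\lambda$ is divisible by $dx_1$. In that case $\{x_1=0,\ \lambda(z)=0\}$ is a subgroup and $d_{q-2}\le Q-3$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{systole}]
For large $m$ and a suitable $\ell$, Lemma~\ref{rip} gives a subspace $V_2$ such that \eqref{ripeq} holds for both $V_2$ and $V_2^\perp$. This is an open condition, so $V_2$ can be chosen rational. Then $\Gamma=\Z^m\times\frac12b(\Lambda_2\Z^m)$ is a lattice with $\delta_n\Gamma\subset\Gamma$. This proves the existence statement. Both systoles are finite, since nilmanifolds have nonzero Betti numbers in all degrees.

Now let $(\G,\Gamma)$ be any such pair. Constants may depend on it, but not on $n$. Fix a smooth triangulation of $M=M_1$ and lift it to $M_n$. Consider a nontrivial $p$-cycle modulo two of volume $V$ in $M_n$. By the deformation theorem it is homologous to a simplicial cycle with at most $CV$ simplices, see \cite[Theorem 1.1.1]{FH}. Apply the diffeomorphism $M_n\to M$ induced by $\delta_{1/n}$. We obtain a nontrivial cycle in $M$ whose support $A$ is a finite union of smooth $p$-simplices and is covered by $CV$ balls of radius $1/n$. Thus
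$$\cS^d_\infty(A)\le CVn^{-d}\qquad\text{for every }d.$$

Let $p=2$ and $d=3-\ep$. If $Vn^{-d}$ were small, Proposition~\ref{width} would give a closed cover of $A$ of small mesh and multiplicity at most two. The inclusion $A\to M$ would then factor, up to homotopy, through the nerve of a slightly larger open cover, which is a graph. So it would vanish on $H_2$, a contradiction.

Let $p=q-2$ and $d=Q-2-\ep$, and let $O\subset\G$ be the preimage of $M\setminus A$. Lift the triangulation to $\G$. Move one vertex of each orbit uniformly in the unit ball around it, independently for different orbits, and move the other vertices equivariantly. Extend this affinely over the simplices. Since $\Gamma$ acts by affine maps, we obtain a map of $M$ homotopic to the identity.

There are finitely many orbits of triangles, and the three vertices of each triangle are independent. If $Vn^{-d}$ were small, Proposition~\ref{linking} would give an outcome in which the boundary of every image triangle bounds a chain in $O$. Replace the triangles by these chains, equivariantly. Since $\G$ is contractible, this does not change the homology class of any $2$-cycle of $M$. So every class in $H_2(M;\Z_2)$ would have a representative disjoint from $A$. By Poincar\'e duality, the cycle supported in $A$ would be trivial.

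In both cases we conclude that $V\ge c\,n^d$.
\end{proof}

\begin{rem}
Free two step groups are $k$-free for every $k$, so Theorem~\ref{surf} gives $d_2=3$ for them in every rank. For the random groups of Theorem~\ref{generic} we do not know whether the error $\ep$ can be removed. Our arguments also leave open the intermediate dimensions $3\le p\le q-3$ and the groups of higher step.
\end{rem}

\end{document}
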